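\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\begin{document}

\title{Compact vs.\ Fractal Avalanches in the Bak--Sneppen Model of Evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scaling theory of the Bak--Sneppen model assumes that an avalanche fills a
finite fraction of the region it spans. Simulations in three dimensions have been
read both for and against this assumption. We prove it in dimensions one, two and
three, for the original nearest-neighbor model and for every finite number of traits
per species. We then derive hyperscaling for the duration, volume and radius of
critical avalanches, and the corresponding laws for lifetimes and for jumps of the
activity. These relations hold up to constant factors, without any scaling hypothesis.
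\end{abstract}

\section{Introduction}

Bak and Paczuski (1996) argued that mass extinctions need no external cause. Their
main evidence was the model of Bak and Sneppen (1993), in which simulated bursts of
evolution have a duration distribution $P(s)\sim s^{-\tau}$, with $\tau\simeq1.07$ on a
chain. They described two theoretical supports. One is the scaling theory of
Paczuski, Maslov, and Bak (1996), which expresses the other exponents through $\tau$
and an avalanche dimension $D$. The other is the exact solution, by Boettcher and
Paczuski (1996), of a version with $M=\infty$ traits per species. The first is
phenomenological. The second does not reach any finite $M$, a gap stressed by Newman
and Palmer (1999).

\subsection{Compact vs.\ Fractal Avalanches}

The scaling theory assumes that an avalanche of radius $R$ in $d$ dimensions covers
of order $R^d$ sites. This is automatic on the original chain, but not in higher
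dimensions. De Los Rios, Marsili, and Vendruscolo (1998) concluded from simulations
that avalanches are fractal for $d>2$. Boettcher and Paczuski (2000), using another
algorithm, found them compact for $d<4$ and marginally compact for $d=4$. We shall
prove the second picture for $d<4$, and show that the covered set has dimension
four when $d=4$.

\subsection{What Has Been Proved}

Maslov (1996) found an exact equation for the merging of avalanches as the threshold
that defines them is raised. Meester and Znamenski (2004) made this hierarchy rigorous
and related it to the stationary state. H\'enard (2026b) recently completed their
program for $M=1$ in every dimension. He proved that the mean duration diverges at
the same threshold $t_c$ at which infinite avalanches appear, that the mean volume is
at most $10/(t_c-t)$, and that $t_c$ is the lower edge of the limiting stationary
fitness distribution. His theorems do not treat the shape of avalanches or their tails
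at $t_c$. For the one-sided chain, where the range obeys a closed equation, H\'enard
(2026a) proved that critical avalanches are finite and gave a power-law lower bound
on the tail of their range.

No closed equation for the range size is known for the isotropic model. Our results
for it are of the kind Kesten (1987) obtained for planar percolation: they relate
critical and near-critical quantities without computing the exponents.

\section{The Model and Its Avalanches}

Each site of $\Z^d$, or of a torus of side $L$, holds a species with $M<\infty$ traits.
Each trait has a fitness. Only the order of the fitnesses matters, so we draw them
from the exponential law of mean one. The level $t$ corresponds to $1-e^{-t}$ in
uniform units. The rule is the following.

\emph{Find the trait of least fitness. Redraw it, together with one uniformly chosen
trait of each of the $2d$ neighboring species.}

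The Bak--Sneppen model is the case $M=1$. We label traits by the group
$V=\Z^d\times\Z_M$. For $y\in V$, $|y|$ and $y_1$ are the Euclidean norm and the first
coordinate of its spatial part. Each update redraws $n_0=2d+1$ traits.

A \emph{$t$-avalanche} starts with all fitnesses above $t$ and a forced update at $0$.
It stops when all fitnesses are again above $t$. Let $S$ be its number of updates,
$A$ the set of traits redrawn, and $R=\max_{y\in A}|y|$. Put
$t_c=\sup\{t:\E_tS<\infty\}$ and write $\P_c$ for the law at $t_c$. For $t<t_c$ we drop
the index $t$ and define
\[
m=\E|A|,\qquad g(y)=\frac{\P(y\in A)}m,\qquad \xi^2=\sum_yg(y)y_1^2,\qquad
S_*=\frac{\E S^2}{\E S}.
\]
Thus $\xi$ is the correlation length and $S_*$ is the cutoff duration. Let
$\P^*(F)=\E[|A|;F]/m$ be the volume-weighted law.

Constants $c,C>0$ may depend on $d$, $M$ and other fixed parameters, but never on
$t$. The symbol $\asymp$ means that a ratio stays between two such constants for all
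$0\le t<t_c$.

\subsection{Scaling in the Critical State}

\begin{theorem}[Compactness]\label{t1}
Let $d\le3$. Then $\E^*|A|^j\asymp\xi^{jd}$ for each $j>0$. For every $\varepsilon>0$
there is $\eta>0$ such that
\[
\P^*\bigl(|A|\ge\eta\xi^d,\ R\le\xi/\eta\bigr)\ge1-\varepsilon\qquad(t<t_c).
\]
For $d\ge4$ and every $\varepsilon>0$, one has $\E^*|A|\ge c\,\xi^{4-\varepsilon}$. For
$d=4$, also $\E^*|A|\le C\xi^{4+\varepsilon}$.
\end{theorem}

\begin{theorem}[Hyperscaling]\label{t2}
Let $d\le3$. Then
\begin{equation}\label{hyper}
\P_c(R>\xi)\asymp\P_c(|A|>\xi^d)\asymp\P_c(S>S_*)\asymp\frac{\E S}{S_*}
\asymp\frac1{(t_c-t)\,\xi^d}.
\end{equation}
Moreover, with $\delta=(4-d)/8$ and for all $n\ge1$,
\begin{equation}\label{bounds}
c\,n^{-\frac d{d+1}+c}\le\P_c(S>n)\le Cn^{-c},\qquad
\E S\ge c\,(t_c-t)^{-1/(1-\delta^2)}.
\end{equation}
\end{theorem}

Now consider the stationary process on the torus, with law $\P^L$. Choose uniformly
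one of the fitnesses drawn in a given step. Its \emph{lifetime} $Y$ is the number of
steps until it is redrawn. Let $X$ be the distance between two consecutive minima.

\begin{theorem}[Punctuated equilibrium]\label{t3}
Let $d\le3$. Both the lower and the upper limits as $L\to\infty$ satisfy
\[
\P^L(Y>S_*)\asymp\frac{\xi^d}{S_*},\qquad \P^L(X>\xi)\asymp\frac1{\E S}.
\]
\end{theorem}

Since $\xi$ and $S_*$ are continuous in $t$ and diverge at $t_c$, these statements
cover all large scales.

\subsection{Comparison with the Scaling Theory}

Let $d\le3$, and suppose that the two basic exponents exist:
$\P_c(S>n)=n^{1-\tau+o(1)}$ and $S_*=\xi^{D+o(1)}$. Substituting in
Theorems~\ref{t2} and~\ref{t3} shows that the exponents defined by
\[
\xi\approx(t_c-t)^{-\nu},\quad \E S\approx(t_c-t)^{-\gamma},\quad
\P(Y>n)\approx n^{1-\tau_{\rm first}},\quad \P(X>r)\approx r^{1-\pi}
\]
exist in the same logarithmic sense, and that
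\[
\nu=\frac1{d-D(\tau-1)},\qquad \gamma=\frac{2-\tau}{1+d/D-\tau},\qquad
\tau_{\rm first}=2-\frac dD,\qquad \pi=1+D(2-\tau).
\]
These are the relations proposed by Paczuski, Maslov, and Bak (1996).

The solvable limit turns out to be singular. For $M=\infty$ one has $\gamma=1$ and
$\tau=3/2$. For every finite $M$, (\ref{bounds}) forces $\gamma\ge64/55$, $16/15$ and
$64/63$ in $d=1,2,3$ respectively, and excludes the $3/2$ law on the chain.

We do not prove that $\tau$ and $D$ exist, and we do not obtain the value $1.07$. Nor
do we prove mean-field behavior for $d>4$. The three theorems depend on none of these
statements.

\section{Theory}

The proof follows the avalanche as $t$ increases. While merging avalanches overlap
little, the volume grows roughly like $\xi^4$ or faster, so for $d<4$ the density rises.
The main task is to exclude avalanches that are sparse and yet overlap heavily, as
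subsets of a sublattice might. We do this by Fourier analysis of the number of times
each trait is redrawn.

\subsection{Raising the Threshold}

We first recall the hierarchy (Maslov 1996; Meester and Znamenski 2004; H\'enard
2026b, Proposition 2.1). Its derivation is the same for every $M$. Let $\omega$ record
the successive updates of an avalanche. If $\omega$ is finite, the last values written
on $A$ have influenced it only by exceeding $t$. They are therefore independent copies
of $t+{\rm Exp}(1)$. As $t$ increases, each $x\in A$ thus launches at rate one an
independent $t$-avalanche $\omega'$, translated to $x$ and appended to $\omega$.
Writing $\omega\oplus_x\omega'$ for the result, we have
\begin{equation}\label{master}
\frac d{dt}\E F(\omega)=\E\sum_{x\in A}\bigl[F(\omega\oplus_x\omega')-F(\omega)\bigr]
\end{equation}
whenever $F$ is constant outside a finite set of finite avalanches.

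Let $\bar S=\min(S,K)$ and let $p\ge1$ be an integer. Since $|A|\le n_0S$,
log-convexity of moments gives
\begin{equation}\label{trunc}
\frac d{dt}\E\bar S^p\le2^pn_0\,\E\bar S\;\E\bar S^p .
\end{equation}
Integrate and let $K\to\infty$. All moments of $S$ are then bounded on $[0,t]$ in terms
of $\E_tS$. By dominated convergence, (\ref{master}) holds below $t_c$ for every $F$
bounded by a polynomial in $S$, and $\E F$ is continuously differentiable. The case
$p=1$ gives
\begin{equation}\label{extend}
\E_{t'}S\le2\E_tS\qquad\text{if }0\le t'-t\le(4n_0\E_tS)^{-1}.
\end{equation}
Hence $t_c>0$, and $\E S$ diverges at $t_c$ if $t_c$ is finite.

Taking $F=S$ gives $d\,\E S/dt=m\,\E S$. We use
\[
u=\log\E S\in[0,\infty)
\]
as the parameter from now on. A dot denotes $d/du=m^{-1}d/dt$.

\subsection{Rare Properties Become Typical}

Call an event $U$ \emph{hereditary} if $\omega\oplus_x\omega'\in U$ whenever $\omega\in U$
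or $\omega'\in U$. Examples are $\{|A|\ge n\}$ and $\{S\ge n\}$.

\begin{lemma}\label{her}
Let $c_1=\frac12(M+2)^{-2}$. Then $c_1m\le\dot m\le m$, $t_c<\infty$, and
$m\asymp(t_c-t)^{-1}$. If $U$ is hereditary, then $q=\P^*(U)$ satisfies
$\dot q\ge c_1q^2(1-q)$. In particular, for $0<\varepsilon<1/2$ there is $T_\varepsilon$,
independent of $U$, such that
\[
q(u)\ge\varepsilon\quad\Longrightarrow\quad q(v)\ge1-\varepsilon\ \text{ for all }v\ge u+T_\varepsilon .
\]
\end{lemma}

\begin{proof}
We begin with the counting argument of H\'enard (2026b, Lemma 3.2), adapted to $M$
traits. Let $A,A'$ be avalanche ranges of sizes $n\le n'$, and order spatial parts
lexicographically. Let $k_\pm$ count the points of $A'$ with positive or negative
spatial part. Then
\[
k=k_++k_-\ge\max(2,n'-M)\ge2n'/(M+2).
\]
List $A$ in decreasing order. If $x$ has $j$ predecessors, at most $j$ positive $z$
satisfy $x+z\in A$. Using the reverse order for negative $z$, we get
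\[
\sum_{x\in A}|(x+A')\setminus A|\ge\sum_{j=0}^{n-1}(k-2j)_+
\ge\frac n{n'}\sum_{j=0}^{n'-1}(k-2j)_+\ge\frac{nk^2}{4n'}\ge2c_1nn' .
\]

Put $a=\E[|A|;U]$ and $\bar a=m-a$, and apply (\ref{master}). Pairs with
$\omega\notin U$, $\omega'\in U$ contribute at least $a\bar a$ to $da/dt$. Pairs with both
in $U$ contribute at least $c_1a^2$, by the last display and exchangeability. The
remaining contributions are nonnegative. On the other hand, $\bar a$ gains only when
neither avalanche is in $U$, and then by at most $|A'|$. So
\[
da/dt\ge a\bar a+c_1a^2,\qquad d\bar a/dt\le\bar a^2 .
\]
This gives the inequality for $q=a/m$. Taking $U$ to be everything, and then empty,
gives $c_1m^2\le dm/dt\le m^2$. Hence $t_c<\infty$. As $\int_0^{t_c}m\,dt=\infty$, we have
$m\to\infty$, and integrating $d(1/m)/dt$ finishes the proof.
\end{proof}

\subsection{Overlap and Spreading}

Define
\[
\beta(y)=\sum_x\P(x\in A\mid y\in A)\,g(y-x)\in[0,1],\qquad B=\sum_y\beta(y)g(y),
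\]
with $\beta(y)=0$ if $g(y)=0$. Then $Bm^2=\E\sum_{x\in A}|A\cap(x+A')|$, so $B$ is the
fraction of incoming volume that is lost to overlap. Equation (\ref{master}) with
$F=1_{\{y\in A\}}$ gives
\begin{equation}\label{geq}
\dot m=(1-B)m,\qquad \dot g=g*g-(1-B+\beta)g .
\end{equation}
The function $g$ is even and invariant under the lattice symmetries. For even $p$,
its moments $\mu_p=\sum_yg(y)y_1^p$ obey
\[
\dot\mu_p=(1+B)\mu_p+\sum_{0<j<p}\binom pj\mu_j\mu_{p-j}-\sum_y\beta(y)g(y)y_1^p,
\]
where the odd moments vanish. In particular,
\begin{equation}\label{xi}
B\le(\log\xi^2)^{\textstyle\cdot}\le1+B .
\end{equation}
For even $p\ge4$ put $\kappa=\mu_p^{2/p}/\xi^2\ge1$. For $0<j<p$ we have
$\mu_j\mu_{p-j}\le\mu_2\mu_{p-2}\le\mu_2\mu_p^{1-2/p}$, and therefore
\begin{equation}\label{kappa}
\dot\kappa\le2^p+(4/p-B)\kappa .
\end{equation}

A ball of radius $r$ contains at most $M(2r+1)^d$ traits, and $A$ always contains a
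point with $|y|\ge1$. Thus $\sum_{y\in A}|y|^p\ge c|A|^{1+p/d}$, which gives
\begin{equation}\label{pack}
\E^*|A|^{p/d}\le C\mu_p\qquad(p\text{ even}).
\end{equation}

Next let $\ell(y)$ be the number of times $y$ is redrawn, so that $\sum_y\ell(y)=n_0S$.
Put $s=n_0\E S$ and
\[
h(y)=\frac{\E\ell(y)}s,\qquad J=\frac{m\,\E\|\ell\|_2^2}{s^2},\qquad
b=\frac{\E\langle\ell,\,h*1_A\rangle}s\in[0,1].
\]
The field $\ell$ is additive under merging, and its support is $A$. Equation
(\ref{master}) gives $(\E\ell)^{\textstyle\cdot}=g*\E\ell$ and
$(\E\|\ell\|_2^2)^{\textstyle\cdot}=\E\|\ell\|_2^2+2s^2b/m$. Hence
\begin{equation}\label{hJ}
\dot h=g*h-h,\qquad \dot J=2b-BJ,\qquad J(0)=1 .
\end{equation}
By the Cauchy--Schwarz inequality, every event $F$ satisfies
\begin{equation}\label{cs}
\E[S;F]\le\E S\,\sqrt{J\,\P^*(F)} .
\end{equation}
In particular $J\ge1$.

Write the characters of $V$ as $\chi=(k,j)\in[-\pi,\pi]^d\times\Z_M$. Call $\chi$
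\emph{high at $u$} if $j\ne0$ or $|k|\ge1/\xi(u)$. A high character stays high, since
$\xi$ is nondecreasing. Put $w(\chi)=1-\hat g(\chi)\in[0,2]$. By (\ref{hJ}),
\begin{equation}\label{hhat}
|\hat h_u(\chi)|\le\exp\Bigl(-\int_0^uw_{u'}(\chi)\,du'\Bigr).
\end{equation}
A single auxiliary function controls $\kappa$, $J$ and $w$.

\begin{lemma}\label{Zlem}
Fix an even $p\ge4$. Define $Z$ by $\dot Z=1+(4/p-B/2)Z$ and $Z(0)=1$. Then
\[
Z\ge1,\qquad \kappa\le CZ,\qquad J\le2Z,\qquad w(\chi)\ge c/Z^2\ \text{ for high }\chi .
\]
\end{lemma}

\begin{proof}
The first three bounds follow by comparison, using (\ref{kappa}) and (\ref{hJ}). From
(\ref{geq}),
\[
\dot w=w(1-w)+Bw-\sum_y\beta(y)g(y)\bigl(1-{\rm Re}\,\chi(y)\bigr)\ge w(B-w).
\]
So $(1/w)^{\textstyle\cdot}\le1-B/w$, whereas $(Z^2)^{\textstyle\cdot}\ge1-BZ^2$. An
inequality $1/w\le CZ^2$ with $C\ge1$ therefore persists once it holds. For $\chi$ high
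at $u$, it is enough to verify it at some $u'\le u$.

If $j\ne0$, then $w_0(\chi)=1-1/n_0$. If $j=0$, put $k_*=1/(d\kappa\xi)$, so that
$|k|\ge k_*(u)$. When $|k|\ge k_*(0)$, we have
$w_0=(2/n_0)\sum_i(1-\cos k_i)\ge c$. Otherwise $|k|=k_*(u')$ for some $u'\le u$. At that
point $\sum_yg(y)|y|^4\le d^2\mu_4\le d^2\kappa^2\xi^4$, so
\[
w\ge\tfrac12|k|^2\xi^2-\tfrac1{24}|k|^4d^2\kappa^2\xi^4\ge\frac1{3d^2\kappa^2}\ge\frac c{Z^2}.
\qedhere
\]
\end{proof}

\subsection{Growth of the Volume}

Fix $\alpha\in[1,4)$ with $\alpha\le d$, and put $\delta=(4-\alpha)/8$. Let
\[
\phi(x)=\int_0^1(1-e^{-\theta x})\,d\theta,\qquad \Phi(u,z)=\E^*\phi(z|A|).
\]
The function $\phi$ is concave and increases from $0$ to $1$. Define the typical volume
$N(u)$ and the density $\lambda$ by
\[
\Phi(u,1/N)=\delta,\qquad \lambda=N/\xi^\alpha .
\]
Since $\phi(x)\le x/2$ and $\phi(4)>3/4$, we have
\begin{equation}\label{quant}
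\P^*(|A|\ge\delta N)\ge\delta/2,\qquad \P^*(|A|\ge4N)\le1/2 .
\end{equation}
The first inequality and (\ref{pack}) with $p=2$ give $N\le C\xi^d$. The second and
Lemma~\ref{her} give
\begin{equation}\label{ahead}
\P^*_u\bigl(|A|\ge4N(v)\bigr)<\varepsilon\qquad\text{if }v\ge u+T_\varepsilon .
\end{equation}

\begin{lemma}\label{grow}
$N$ is nondecreasing, and $(\log\lambda)^{\textstyle\cdot}\ge2\delta-2B/\delta$.
\end{lemma}

\begin{proof}
We use a Laplace transform, as is standard for additive coagulation (Menon and Pego
2004; see also H\'enard 2026b), and keep track of the overlap. Let
$\psi(n)=zn-1+e^{-zn}=zn\,\phi(zn)$. Since $0\le\psi'\le z$,
\[
\psi(|A\cup(x+A')|)\ge\psi(|A|+|A'|)-z|A\cap(x+A')| .
\]
Equation (\ref{master}) then yields
\[
\frac d{dt}(zm\Phi)\ge zm^2(1-B)-\E\bigl[|A|e^{-z|A|}\bigr]\,\E\bigl[1-e^{-z|A|}\bigr].
\]
The last two expectations equal $m(1-\Phi-z\Phi_z)$ and $zm(1-\Phi)$. Hence
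\[
\dot\Phi\ge(1-\Phi)(\Phi-B+z\Phi_z).
\]
Also $\dot\Phi\ge0$ by Lemma~\ref{her}, and $0<z\Phi_z\le\Phi$ by concavity. At $z=1/N$ we
have $(\log N)^{\textstyle\cdot}=\dot\Phi/(z\Phi_z)$. This is always nonnegative, and is at
least $(1-\delta)(2-B/\delta)$ when $B\le\delta$. In all cases it is at least
$2(1-\delta)(1-B/\delta)$. By (\ref{xi}), it remains to subtract $\alpha(1+B)/2$ and use
$\alpha/2=2-4\delta$.
\end{proof}

\subsection{Avalanches Are Compact}

\begin{lemma}\label{main}
Take $p\ge32/\delta^2$ in Lemma~\ref{Zlem}. Then
$\Theta=\log\lambda-(4/\delta)\log Z$ is bounded below on $[0,\infty)$.
\end{lemma}

\begin{proof}
Let $Z_0=8/\delta^2$ and $\mathcal E=\{u:Z(u)\le Z_0\}$. When Lemma~\ref{grow} is
combined with the equation for $Z$, the terms in $B$ cancel:
\begin{equation}\label{theta}
\dot\Theta\ge\frac{3\delta}2-\frac4{\delta Z}\ge\delta-\frac4\delta\,1_{\mathcal E}.
\end{equation}
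Suppose that $\Theta$ is not bounded below. Fix a large $T$. There are then $v\ge T$
with $\Theta(v)=\min_{[0,v]}\Theta$ and with $\Theta(v)$ as negative as we please.

Put $v_0=v-T$. By (\ref{theta}), $v\in\mathcal E$, and $\mathcal E\cap[v_0,v]$ has measure
at least $\delta^2T/4$. Let $v_1$ be the first point at which $\mathcal E\cap[v_0,v_1]$ has
measure $\delta^2T/8$. Then $v_1\in\mathcal E$ and $v-v_1\ge\delta^2T/8$. By (\ref{hhat})
and Lemma~\ref{Zlem},
\[
|\hat h_u(\chi)|\le e^{-cT}\qquad\text{if $u\ge v_1$ and $\chi$ is high at $v_0$},
\]
with $c$ independent of $T$ and $v$. The other characters have normalized Haar measure
at most $\xi(v_0)^{-d}$. For $u\ge v_1$, Parseval's identity therefore gives
\[
\langle\ell,h*1_A\rangle\le n_0S\,|A|\,\xi(v_0)^{-d}+e^{-cT}\|\ell\|_2\,|A|^{1/2}.
\]

Let $v_1\le u\le v-T_\varepsilon$. Use the last bound on $\{|A|<4N(v)\}$. On the
complement use $\langle\ell,h*1_A\rangle\le n_0S$, together with (\ref{cs}) and
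(\ref{ahead}). The result is
\[
b\le4N(v)\,\xi(v_0)^{-d}+e^{-cT}\sqrt J+\sqrt{J\varepsilon}.
\]
We know that $J\ge1$, $\xi(0)\le\xi(v)\le e^T\xi(v_0)$, $\alpha\le d$ and $Z(v)\le Z_0$.
Consequently
\[
b/J\le Ce^{dT+\Theta(v)}+e^{-cT}+\sqrt\varepsilon .
\]
Choose first $\varepsilon$, then $T$, then $v$, so that each term is at most
$\delta^2/12$.

By (\ref{hJ}), $B=2b/J-(\log J)^{\textstyle\cdot}$. Since $b/J\le1$ everywhere and
$J(v_1)\le2Z_0$,
\[
\int_{v_1}^vB\,du\le\frac{\delta^2}2(v-v_1)+2T_\varepsilon+\log(2Z_0).
\]
Lemma~\ref{grow} now gives
\[
\Theta(v)-\Theta(v_1)\ge\frac{\delta^3T}8-\frac2\delta\bigl(2T_\varepsilon+\log(2Z_0)\bigr)
-\frac4\delta\log Z_0 .
\]
This is positive if $T$ was chosen large enough, contradicting the choice of $v$.
\end{proof}

Thus $N\ge c\,\xi^\alpha$ and $Z\le C\lambda^{\delta/4}$. For $d\ge4$ we may take $\alpha$
arbitrarily close to $4$, and (\ref{quant}) gives $\E^*|A|\ge c\,\xi^\alpha$. For $d=4$ we
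also have $\lambda\le C\xi^{4-\alpha}$, so (\ref{pack}) gives
$\E^*|A|\le CZ^2\xi^4\le C\xi^{8-\alpha}$. This proves Theorem~\ref{t1} for $d\ge4$.

\emph{From here on $d\le3$ and $\alpha=d$.} Then $\lambda\le C$, so $Z\le C$, and
\begin{equation}\label{core}
N\asymp\xi^d,\qquad J\le C,\qquad \int_u^{u+T}B\,du'\ge\delta^2T-C\quad(u,T\ge0).
\end{equation}
The last bound comes from integrating Lemma~\ref{grow}. Inserted in (\ref{kappa}), it
shows that $\mu_p\le C_p\xi^p$ for every large even $p$. With (\ref{pack}) and
(\ref{quant}) this gives $\E^*|A|^j\asymp\xi^{jd}$. Inserted in (\ref{geq}), it gives
$m\le C(\E S)^{1-\delta^2}$, which is the bound on $\E S$ in (\ref{bounds}).

\subsection{Durations}

Define a duration scale and a probability scale by
\[
\sigma=\frac{N\,\E S}m,\qquad \Pi=\frac mN=\frac{\E S}\sigma\asymp\frac1{(t_c-t)\xi^d}.
\]
Let $c_0=\delta^2/2$. By (\ref{geq}), (\ref{xi}) and (\ref{core}), each of
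$f=\xi,N,\sigma$ satisfies
\begin{equation}\label{reg}
c\,e^{c_0T}\le f(u+T)/f(u)\le Ce^{CT}\qquad(u,T\ge0).
\end{equation}
Also, $\Pi$ changes by a bounded factor over bounded intervals of $u$.

\begin{lemma}\label{typ}
We have $\E^*S\le C\sigma$ and $S_*\asymp\sigma$. For every $\varepsilon>0$ there is
$\eta>0$ such that, for all $u$, the event
\[
\mathcal T=\{\eta N\le|A|\le N/\eta,\ \ \eta\sigma\le S\le\sigma/\eta\}
\]
has $\P^*(\mathcal T)\ge1-\varepsilon$, and hence $\P(\mathcal T)\ge(1-\varepsilon)\eta\Pi$.
\end{lemma}

\begin{proof}
From $n_0S\le|A|^{1/2}\|\ell\|_2$ and $J\le C$ we get
\[
\E[|A|S]\le\bigl(\E|A|^3\;\E\|\ell\|_2^2\bigr)^{1/2}\le CN\,\E S .
\]
So $\E^*S\le C\sigma$. Markov's inequality now takes care of both upper limits in
$\mathcal T$.

For the lower limit on $|A|$, apply Lemma~\ref{her} to $\{|A|\ge\delta N(u-T)\}$ with a
large fixed $T$, and use (\ref{quant}) and (\ref{reg}). For $u<T$ the scales are
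bounded, so there is nothing to prove.

For $S$, take $\eta$ with $J\,\P^*(|A|<\eta N)\le1/4$. Then $\E[S;|A|<\eta N]\le\E S/2$ by
(\ref{cs}), while
\[
\E\bigl[S;\ |A|\ge\eta N,\ S<\eta\sigma/4\bigr]\le\frac{\eta\sigma}4\,\frac m{\eta N}=\frac{\E S}4 .
\]
Hence $\E[S;S\ge\eta\sigma/4]\ge\E S/4$, and (\ref{cs}) gives
$\P^*(S\ge\eta\sigma/4)\ge1/(16J)\ge c$. Lemma~\ref{her} and (\ref{reg}) bring this
probability as close to one as desired, at the cost of decreasing $\eta$.

Finally, (\ref{master}) gives $\dot S_*=2\E^*S\le C\sigma$, so $S_*\le C\sigma$ by
(\ref{reg}). Conversely, $\E S^2\ge\eta^2\sigma^2\P(\mathcal T)\ge c\,\sigma\E S$.
\end{proof}

In what follows, $\mathcal T$ is the event obtained for $\varepsilon=1/2$, and $\eta_0$ is
its constant.

\subsection{Critical Avalanches}

On $\mathcal T$ we also have $R\ge c\,\xi$. The quantities $S$, $|A|$ and $R$ increase
with $t$. Using $\mathcal T$ at $u+T$ for a large fixed $T$, together with (\ref{reg}), we
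see that the three probabilities in (\ref{hyper}) are at least $c\Pi$.

For the upper bounds let $t<t'\le t_c$ and $\Delta=t'-t$, so that $\Delta m\le C$. A
$t'$-avalanche is a succession of $t$-avalanches. At the end of each, every point of its
range independently has fitness at most $t'$ with probability $1-e^{-\Delta}$. Each such
value launches at most one later $t$-avalanche.

The $t'$-avalanche can therefore be realized as a rooted subtree of the following
branching process. The root is a $t$-avalanche at $0$. At each point of its range, each
member has a Poisson number of children with mean $\Delta$. The children are independent
$t$-avalanches started at that point.

Given $\varepsilon\le1/2$, use Lemma~\ref{typ} to choose $\eta$ with
$\Delta\,\E[|A|;S<\eta\sigma]\le\varepsilon$. Call a member \emph{big} if its duration is at
least $\eta\sigma$. This has probability at most $\Pi/\eta$. The expected number of
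members of generation $i$ with no big strict ancestor is at most $\varepsilon^i$. So
\begin{equation}\label{big}
\P(\text{some member is big})\le2\Pi/\eta .
\end{equation}
Restricted to the complementary event, the total duration and total volume have
expectations at most $2\E S$ and $2m$. Markov's inequality gives, for each fixed $K>0$,
\begin{equation}\label{upper}
\P_c(S\ge K\sigma)+\P_c(|A|\ge KN)\le C_K\Pi .
\end{equation}

\subsubsection*{The radius}

We must still exclude long thin avalanches. The idea of separating large and small
clusters in a recursion for the radius comes from percolation (Kozma and Nachmias 2011).

Choose $\theta$ with $(1-2\theta)^{-1}=e^{c_0/4}$. Let $p$ be any integer so large that
\begin{equation}\label{pchoice}
3e^{c_0p/4}<e^{c_0(p-d)/2}.
\end{equation}
Put $\Psi(u)=\sup_rr^p\,\P(R>r)$. This is locally bounded, since $R\le S$. Let
$a_0=1-\theta$ and $a_i=\theta/(i(i+1))$ for $i\ge1$, so that $\sum a_i=1$.

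If the $t'$-avalanche has radius greater than $r$, some line of descent reaches beyond
distance $r$. Let its members have starting points $x_0=0,x_1,\dots$ and radii
$R_0,R_1,\dots$ about these points. Then $R_i>a_ir$ for some $i$. Choose $\varepsilon$ with
$\sum_{i\ge1}\varepsilon^ia_i^{-p}\le1$. By (\ref{big}),
\begin{equation}\label{r1}
\P_{t'}(R>r)\le C\Pi+r^{-p}\Psi\sum_{i\ge0}\varepsilon^ia_i^{-p}
\le C\Pi+2(1-\theta)^{-p}r^{-p}\Psi .
\end{equation}

Now let $t'$ correspond to $u+\frac12$, so that $\Delta m\le\frac12$. Take the last $i$ on
the line with $R_i>a_ir$. The later radii sum to at most $\theta r$, so
$|x_i|+R_i>(1-\theta)r$. Hence either $R_i>(1-2\theta)r$, or else $|x_i|>\theta r$ and
$R_i>a_ir$. The expected number of members of generation $i$ that start at $x$ is at most
$2^{-i}g^{*i}(x)$, and $g^{*i}$ has second moment $i\,d\,\xi^2$. Therefore
\begin{equation}\label{r2}
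\P_{t'}(R>r)\le r^{-p}\Psi\Bigl(2(1-2\theta)^{-p}
+\frac{d\,\xi^2}{\theta^2r^2}\sum_{i\ge1}i\,2^{-i}a_i^{-p}\Bigr).
\end{equation}
Use (\ref{r2}) for $r\ge K\xi$, with $K$ a large constant, and (\ref{r1}) for $r<K\xi$.
This gives
\[
\Psi(u+\tfrac12)\le3e^{c_0p/4}\,\Psi(u)+C\xi^p\Pi .
\]
Since $\xi^p\Pi\asymp m\,\xi^{p-d}$, (\ref{reg}) shows that its value at $u-i/2$ is at most
$Ce^{-c_0(p-d)i/2}$ times its value at $u$. By (\ref{pchoice}), iteration gives
\begin{equation}\label{rtail}
\P(R>r)\le C\Pi\,(\xi/r)^p .
\end{equation}
Now (\ref{r1}) with $t'=t_c$ yields $\P_c(R>\xi)\le C\Pi$, and (\ref{hyper}) is proved.

Since $\E|A|^2\le CmN$, (\ref{rtail}) and the Cauchy--Schwarz inequality also give
\begin{equation}\label{rstar}
\P^*(R>r)\le C(\xi/r)^{p/2}.
\end{equation}
With Lemma~\ref{typ}, this completes Theorem~\ref{t1}.

\subsubsection*{The power-law bounds}

By Lemma~\ref{her} and (\ref{xi}), $\sigma\le Ce^{(d+1-c_1)u}$. Since
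$\P_c(S>\sigma)\ge c\,e^u/\sigma$ and $\sigma$ takes all large values, the lower tail bound
in (\ref{bounds}) follows.

For the upper bound take $t'=t_c$ and condition on a root in $\mathcal T$. By (\ref{big}),
the number of its children whose subtrees contain a big member is Poisson with mean at
most $CN\Delta\Pi\le C$. So there are none with probability at least $c$. The subtrees of the
other children are independent of this event, and their expected total duration is at
most $CN\Delta\,\E S\le C\sigma$. Hence
$\P_c(\eta_0\sigma\le S\le K\sigma)\ge c\Pi$ for some constant $K$. By (\ref{upper}),
\[
\P_c(S>K\sigma)\le(1-c)\,\P_c(S\ge\eta_0\sigma).
\]
Iterating over a geometric sequence of values of $\sigma$ completes Theorem~\ref{t2}.

\subsection{Lifetimes and Jumps}

On a torus, cut the stationary history at the steps after which all fitnesses exceed
$t$. From any configuration, such a step occurs within $ML^d$ updates with probability
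at least $e^{-tn_0ML^d}$. Up to translation, the pieces are independent torus
$t$-avalanches. They form a stationary renewal process of intensity $1/\E^LS$, where
$\E^L$ refers to a single torus avalanche.

Torus avalanches obey (\ref{trunc}) and (\ref{extend}), and agree with lattice
avalanches on $\{S<L/4\}$. If $\E^L_tS$ stays bounded as $L\to\infty$, so do all moments,
and then $\E^L_tF\to\E_tF$ for polynomially bounded $F$. In that case (\ref{extend})
carries the boundedness to $t+(8n_0\E_tS)^{-1}$. Starting from $t=0$, finitely many such
steps give convergence at any $t<t_c$. All bounds below refer to the lower or upper
limit as $L\to\infty$.

\subsubsection*{Lifetimes}

Let $Q(n)$ be the expected number of distinct traits redrawn in $n$ consecutive steps.
By stationarity,
\[
n_0\,\P^L(Y>n)=Q(n+1)-Q(n),
\]
so $Q$ is concave. The avalanches that meet a window of $n$ steps cover all of its
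traits. The avalanche containing the middle step lies inside the window if its duration
is at most $n/2$. Thus
\[
\frac{\E^L[|A|S;\,S\le n/2]}{\E^LS}\le Q(n)\le\frac{\E^L[|A|(S+n-1)]}{\E^LS}.
\]
By Lemma~\ref{typ}, $Q(n)\le CN(1+n/\sigma)$ for all $n$, and $Q(n)\ge cN$ for
$n\ge2\sigma/\eta_0$.

Take $n=\lfloor S_*\rfloor$. Concavity gives $\P^L(Y>n)\le Q(n+1)/(n+1)\le CN/\sigma$. Next
let $n'=n+\lceil2\sigma(u+T)/\eta_0\rceil$. For a large fixed $T$, (\ref{reg}) gives
$n'\le C\sigma(u)$ and
\[
Q(n')-Q(n)\ge cN(u+T)-CN(u)\ge N(u).
\]
Concavity now gives $\P^L(Y>n)\ge cN/\sigma$. This proves the first half of
Theorem~\ref{t3}.

\subsubsection*{Jumps}

Let $K_r$ count the jumps longer than $r$ inside an avalanche, and let $x_{\rm last}$ be the
position of its last update. Each avalanche is followed by one further jump, so
\[
\frac{\E^LK_r}{\E^LS}\le\P^L(X>r)\le\frac{\E^LK_r+1}{\E^LS}.
\]
Equation (\ref{master}) gives $(e^{-u}\E K_r)^{\textstyle\cdot}=e^{-u}j_r(u)$, where
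\[
j_r(u)=m^{-1}\,\E\,\#\{x\in A:|x-x_{\rm last}|>r\}.
\]
Letting $L\to\infty$ and then $t\uparrow t_c$, we obtain the exact formula
\[
\lim_{L\to\infty}\P^L(X>r)=\int_0^\infty e^{-v}j_r(v)\,dv .
\]

Set $r=\xi(u)$. For $v\le u$, (\ref{rstar}) with $p\ge4/c_0$ and (\ref{reg}) give
\[
j_r(v)\le\P^*_v(2R>r)\le Ce^{-2(u-v)} .
\]
Since also $j_r\le1$, the integral is at most $Ce^{-u}$. For $v\ge u+T$ with a large
fixed $T$, (\ref{quant}) and (\ref{reg}) give
\[
j_r(v)\ge\tfrac12\,\P^*_v\bigl(|A|\ge2M(2r+1)^d\bigr)\ge\delta/4 .
\]
So the integral is at least $c\,e^{-u}$. As $e^u=\E S$, Theorem~\ref{t3} is proved.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}

\item Bak, P., Paczuski, M. (1996): Mass extinctions vs.\ uniformitarianism in
biological evolution. arXiv preprint, February 1996

\item Bak, P., Sneppen, K. (1993): Punctuated equilibrium and criticality in a simple
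model of evolution. Phys. Rev. Lett. {\bf 71}, 4083--4086

\item Boettcher, S., Paczuski, M. (1996): Exact results for spatiotemporal correlations
in a self-organized critical model of punctuated equilibrium. Phys. Rev. Lett.
{\bf 76}, 348--351

\item Boettcher, S., Paczuski, M. (2000): $d_c=4$ is the upper critical dimension for the
Bak--Sneppen model. Phys. Rev. Lett. {\bf 84}, 2267; arXiv:cond-mat/9911273

\item De Los Rios, P., Marsili, M., Vendruscolo, M. (1998): High-dimensional
Bak--Sneppen model. Phys. Rev. Lett. {\bf 80}, 5746--5749

\item H\'enard, O. (2026a): Critical avalanche tails in the one-dimensional anisotropic
Bak--Sneppen model. arXiv:2608.10992

\item H\'enard, O. (2026b): Avalanche sharpness and the stationary state of the
Bak--Sneppen model on $\Z^d$. arXiv:2611.21862

\item Kesten, H. (1987): Scaling relations for 2D-percolation. Commun. Math. Phys.
{\bf 109}, 109--156

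\item Kozma, G., Nachmias, A. (2011): Arm exponents in high dimensional percolation.
J. Amer. Math. Soc. {\bf 24}, 375--409

\item Maslov, S. (1996): Infinite series of exact equations in the Bak--Sneppen model of
biological evolution. Phys. Rev. Lett. {\bf 77}, 1182--1185

\item Meester, R., Znamenski, D. (2004): Critical thresholds and the limit distribution
in the Bak--Sneppen model. Commun. Math. Phys. {\bf 246}, 63--86

\item Menon, G., Pego, R. L. (2004): Approach to self-similarity in Smoluchowski's
coagulation equations. Commun. Pure Appl. Math. {\bf 57}, 1197--1232

\item Newman, M. E. J., Palmer, R. G. (1999): Models of extinction: a review.
arXiv:adap-org/9908002

\item Paczuski, M., Maslov, S., Bak, P. (1996): Avalanche dynamics in evolution, growth,
and depinning models. Phys. Rev. E {\bf 53}, 414--443

\end{list}
\end{document}
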